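\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{Def}{Definition}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Example}[Def]{Example}
\newtheorem{Step}{Step}
\newenvironment{Exa}{\begin{Example}\rm}{\end{Example}}

\newcommand{\proofof}[1]{\medskip\noindent{\bf Proof of #1.}}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\C}{{\bf C}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\PP}{{\bf P}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cW}{{\cal W}}
\newcommand{\cK}{{\cal K}}
\newcommand{\fbd}{{\rm fbd}}
\newcommand{\Exc}{{\rm Exc}}
\newcommand{\codim}{\mathop{\rm codim}\nolimits}

\title{Purity theorems for special fibres\\ of holomorphic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

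\begin{abstract}
We prove optimal bounds on the codimension of the sets along which a
map to a manifold degenerates. If the general fibre has dimension $k$
and degree $\delta$, then every component of the set where the fibre
dimension jumps has codimension less than $\binom{k+\delta+1}{\delta}$.
For an arbitrary local system, the set where $s$ local invariants are
lost has codimension at most $s$. The direct image of a local system of
rank $r$ on a Zariski open subset of $\PP^n$ has the cohomology of a
constant sheaf in degrees up to $n-r$.
\end{abstract}

\section{Introduction.}

By a theorem of van der Waerden \cite[21.12.12]{EGA}, the exceptional
set of a birational map to a smooth variety has pure codimension one.
For maps of higher degree this fails, but Kwieci\'nski and Tworzewski
\cite{KT} found that a small exceptional set forces a large degree. If
a generically finite map to a $d$-dimensional manifold has an isolated
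fibre of dimension $w>0$, then its degree is at least $[(d-1)/w]$.

Finite maps obey restrictions of the same kind. Gaffney and Lazarsfeld
\cite{GL} bounded the codimension of their higher ramification loci,
and showed that a normal covering of $\PP^n$ of degree $\delta\leq n+1$
is totally ramified somewhere. Lazarsfeld \cite{La} proved that a
smooth covering has the rational cohomology of $\PP^n$ in degrees up to
$n+1-\delta$. Later work, such as \cite{KM} and \cite{Tu}, replaced
$\PP^n$ by other homogeneous spaces.

In all these theorems the general fibre is a finite set, and it is
measured by its number of points. The purpose of this paper is to
remove that restriction. A fibre of positive dimension can be measured
by its degree or by its Betti numbers, and we obtain sharp results in
both cases.

The degree controls the jumps of the fibre dimension (Theorem
\ref{jump}). This extends van der Waerden's theorem to every morphism
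from a quasiprojective variety to a smooth one. For discrete fibres it
replaces $[(d-1)/w]$ by $d-w$, and then it holds for arbitrary
holomorphic maps (Theorem \ref{discrete}). For linear fibres, the
closest earlier results are Tango's theorem on maps to Grassmannians
\cite{Ta} and the height bounds over regular rings in \cite{EHU}.

The Betti numbers control the monodromy. We prove theorems of
Gaffney--Lazarsfeld type and of Lazarsfeld type for all local systems,
with no assumption on the monodromy group or on the singularities of
the discriminant (Theorems \ref{mono} and \ref{vanish}). It follows,
for instance, that an irreducible local system of small rank on a
Zariski open subset of $\PP^n$ is already irreducible near a single
point. We also get a lower bound for the Betti numbers of the general
fibre of a map with an isolated special fibre (Theorem \ref{betti}).

\section{Statement of results.}

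Analytic spaces are reduced and carry the transcendental topology. A
property holds at the {\it general} point of an irreducible space if
it holds outside a countable union of proper analytic subsets. We write
$\fbd_xf=\dim_xf^{-1}(f(x))$. If $X$ has pure dimension $d+k$, with
$k\geq0$, and $Y$ is a manifold of dimension $d$, then the {\it
exceptional set} of $f:X\to Y$ is the analytic set
$$\Exc(f)=\{x\in X:\ \fbd_xf>k\}.$$

\begin{Def}
A subset $X\subset Y\times\PP^N$ is called {\bf quasiprojective over}
$Y$ if it is the difference of two closed analytic subsets. The {\bf
degree} of a pure-dimensional fibre of $X\to Y$ is the degree of its
closure in $\PP^N$.
\end{Def}

By passing to the graph, this covers every morphism from a
quasiprojective variety. Put
$$c(k,\delta)=\binom{k+\delta+1}{\delta}-1 .$$

\begin{Thm}
\label{jump}
Let $Y$ be a connected manifold of dimension $d$. Let $X$ be
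quasiprojective over $Y$ and of pure dimension $d+k$. If the general
fibre of $f:X\to Y$ has degree at most $\delta$, then every irreducible
component of $\Exc(f)$ has codimension at most $c(k,\delta)$ in $X$.
\end{Thm}

Van der Waerden's theorem is the case $c(0,1)=1$. The bound does not
depend on $d$, on $N$, on the size of the jump or on the singularities
of $X$. It is attained for all $k\geq0$ and $\delta\geq1$.

\begin{Exa}
\label{universal}
Let $Y$ be the vector space of forms of degree $\delta$ on $\PP^{k+1}$
and let $X\subset Y\times\PP^{k+1}$ be the universal hypersurface. Then
$\Exc(f)=\{0\}\times\PP^{k+1}$ has codimension $\dim Y-1=c(k,\delta)$.
\end{Exa}

The target must be smooth: the cone of $2\times m$ matrices of rank at
most one has a resolution whose exceptional set is a line, of
codimension $m$.

\begin{Cor}
\label{tango}
Let $T\subset\PP^n\times\PP^N$ be a closed irreducible variety whose
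fibres over $\PP^n$ all have dimension $k$, the general one having
degree $\delta$. If the image $W$ of $T$ in $\PP^N$ has dimension
greater than $k$, then
$$n\leq\dim W-k-1+c(k,\delta).$$
\end{Cor}

To see this, apply Theorem \ref{jump} to the cone over $T$ in
$\C^{n+1}\times\PP^N$, whose exceptional set is $\{0\}\times W$. For
$\delta=1$ the inequality reads $n\leq\dim W$, which gives Tango's
theorem.

For $k=0$ no projective embedding is needed. The next theorem is stated
in the generality of \cite[Theorem 14]{KT}.

\begin{Thm}
\label{discrete}
Let $f:X\to Y$ be a holomorphic map from an analytic space to a
manifold, both of pure dimension $d$. Suppose that the fibres over a
dense subset of $Y$ have at most $\delta$ points. Then every
irreducible component of $\Exc(f)$ has codimension at most $\delta$.
\end{Thm}

We now turn to topology. Let $D$ be a hypersurface in a connected
manifold $Y$, let $j:Y\setminus D\to Y$ be the inclusion, and let $\cL$
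be a local system of rank $r$ on $Y\setminus D$. The main example is
the $q$-th cohomology of the fibres of a proper map whose discriminant
lies in $D$. Let $\Gamma$ be the monodromy group of $\cL$. The {\it
local monodromy group} $\Gamma_y\subset\Gamma$ is the image of
$\pi_1(B_y\setminus D)$, where $B_y$ is a small ball around $y$. It is
defined up to conjugacy, and its invariants form the stalk at $y$ of
the sheaf $j_*\cL$ (the ordinary, not the derived, direct image).

\begin{Def}
For a subgroup $H\subset GL_r(\C)$, let $v(H)$ be the codimension of
the space of vectors fixed by $H$. Let $a(H)+1$ be the dimension of the
linear span of $H$, and let $g(H)$ be the dimension of its Zariski
closure.
\end{Def}

\begin{Thm}
\label{mono}
Let $\cL$ have complex coefficients. Let $\lambda$ be $v$ or $a$; if
the monodromy around every component of $D$ is unipotent, then
$\lambda=g$ is also allowed.
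\begin{enumerate}
\item For every $s\geq0$, the set $\{y\in Y:\lambda(\Gamma_y)\geq s\}$
is analytic and all its irreducible components have codimension at most
$s$.
\item If $Y=\PP^n$, then $\lambda(\Gamma_y)\geq\min\{n,\lambda(\Gamma)\}$
for some point $y$.
\end{enumerate}
\end{Thm}

For the permutation representation of a normal covering $f$ of degree
$\delta$ one has $v(\Gamma_y)=\delta-\#f^{-1}(y)$, and we recover the
totally ramified point of \cite{GL}. In general, the theorem says that
monodromy of small rank is concentrated at one point.

\begin{Cor}
\label{point}
Let $Y=\PP^n$ and take complex coefficients.
\begin{enumerate}
\item If $\cL$ is irreducible and $n\geq r^2-1$, then some $\Gamma_y$
is irreducible.
\item If $n\geq r^2$, then two irreducible local systems of rank $r$
which are isomorphic on each $B_y\setminus D$ are isomorphic.
\item Let $f:X\to\PP^n$ be a surjective map from a projective manifold,
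with general fibre $F$, and let $b_q(F)\leq n$. Then there is a point
$y$ such that every class in $H^q(F)$ which extends to $f^{-1}(B_y)$
extends to $X$.
\end{enumerate}
\end{Cor}

\begin{Exa}
Let $D\subset\PP^n$ consist of $m$ general quadrics. Let $\cL$ be the
sum of the trivial character and the $m$ characters defined by the
square roots of their equations. Then $v(\Gamma)=a(\Gamma)=m$, while
$v(\Gamma_y)=a(\Gamma_y)$ is the number of quadrics through $y$. So
both parts of Theorem \ref{mono} are sharp.
\end{Exa}

The next theorem, in which the coefficients may lie in any field, is a
topological analogue of the syzygy theorem \cite{EG}: a small rank
forces cohomology to vanish.

\begin{Thm}
\label{vanish}
Let $\cL$ be any local system of rank $r\geq1$ on $Y\setminus D$.
\begin{enumerate}
\item If $Y$ is a ball in $\C^d$, then $H^i_c(Y,j_*\cL)=0$ for
$i\leq d-r$.
\item If $Y=\PP^n$, then the natural map
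$$H^i(\PP^n)\otimes H^0(\PP^n\setminus D,\cL)\longrightarrow
H^i(\PP^n,j_*\cL)$$
is an isomorphism for $i\leq n-r$.
\end{enumerate}
\end{Thm}

Lazarsfeld's theorem is the case of the permutation representation of a
smooth covering, taken modulo constants. For $i=1$ the theorem is a
local-to-global principle: if $r<n$, then a nonzero class in
$H^1(\PP^n\setminus D,\cL)$ stays nonzero on some $B_y\setminus D$. In
particular, a normal function of rank less than $n$ with nonzero
rational class has a singular point in the sense of \cite{GG}. The
range of degrees cannot be enlarged.

\begin{Exa}
Let $n\geq r+2$ and let $p_0,\dots,p_{r+1}$ be general forms of one
large degree on $\PP^n$. Their common zero set $Z$ is smooth of
dimension $m=n-r-2$, and $b_m(Z)\geq2$. Let $X\subset\PP^n\times\PP^1$
be the smooth hypersurface $\sum p_i\,s^it^{r+1-i}=0$ and let $f$ be the
first projection. Then $R^1f_*\Q=0$, $R^2f_*\Q=\Q_Z$ and
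$f_*\Q=\Q\oplus j_*\cL$, where $\cL$ has rank $r$ and no invariants. By
the Lefschetz theorem in $\PP^n\times\PP^1$, the map
$H^{m+2}(X)\to H^m(Z)$ has rank at most one. So the differential $d_3$
of the Leray spectral sequence is nonzero on $H^m(Z)$. Since $\Q$ is a
direct summand of $Rf_*\Q$, we get $H^{n-r+1}(\PP^n,j_*\cL)\neq0$.
\end{Exa}

Finally we return to isolated special fibres. We denote reduced Betti
numbers by $\tilde b_p$.

\begin{Thm}
\label{betti}
Let $f:X\to Y$ be a projective surjective map of connected manifolds,
with general fibre $F$ and $d=\dim Y$. Suppose that the specialization
map $H^*(f^{-1}(y),\Q)\to H^*(F,\Q)$ is injective for $y\neq y_0$ but
not for $y=y_0$, and let $q$ be the lowest degree of its kernel. If
$q<2\codim_Xf^{-1}(y_0)$, then
$$\tilde b_p(F)\geq d-q+p\qquad\mbox{for some }\ 0\leq p<q.$$
\end{Thm}

Suppose, for instance, that all fibres are finite except one, of
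dimension $w\leq d-2$. Then $q\leq2$, and the degree of $f$ is at least
$d-1$. So for such maps of manifolds the denominator in the bound of
\cite{KT} can be dropped. Example \ref{universal} with $k=0$ gives
equality.

\section{Jumps of the fibre dimension.}

We shall cut the fibres by a hyperplane and discard the components
which fall into it. This device comes from the intersection algorithm
of St\"uckrad and Vogel (see \cite{FOV}, \cite{Tw}). As in \cite{KT},
smoothness of $Y$ is used to bound the dimension of intersections from
below.

In this section $Y$ is a manifold of dimension $d$, the set
$X\subset Y\times\PP^N$ is quasiprojective over $Y$, and $k\geq-1$. We
only assume that
$$\dim_xX\geq d+k\qquad\mbox{for all }x\in X. \eqno(*)$$
For a closed irreducible analytic set $Z\subset Y$, the set $f^{-1}(Z)$
is the intersection of $X$ with $Z\times\PP^N$ in a manifold. Hence all
its components have dimension at least $\dim Z+k$. Put
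$$E(X,Z,k)=\{x\in f^{-1}(Z):\ \fbd_xf>k\}.$$
This set and its components are again quasiprojective over $Y$. By
Remmert's proper mapping theorem, the closures of their images in $Y$
are analytic. We write $X_z$ for the fibre over $z$ and $\deg_kX_z$ for
the sum of the degrees of its $k$-dimensional components.

\begin{Lem}
\label{semi}
Let $k\geq0$. Suppose that $\dim X_z\leq k$ and $\deg_kX_z\leq\delta$
for general $z\in Z$. Then $\deg_kX_z\leq\delta$ for every $z\in Z$.
\end{Lem}

\proofof{Lemma \ref{semi}}
Let $m=\deg_kX_z$. For a general linear space $\Lambda$ of codimension
$k$, the set $X_z\cap\Lambda$ has $m$ isolated points. At each of them
the germ of $X\cap(Y\times\Lambda)$ is finite over $Y$ and has
dimension at least $d$, so it maps onto the germ of $Y$. Thus
$X_{z'}\cap\Lambda$ has at least $m$ isolated points for all $z'$ near
$z$. For general $z'\in Z$, B\'ezout's theorem gives $m\leq\delta$.
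\qed

Theorem \ref{jump} is the case $Z=Y$ of the following proposition.

\begin{Prop}
\label{induct}
Assume $(*)$. Suppose that $\dim X_z\leq k$ and $\deg_kX_z\leq\delta$
for general $z\in Z$. Then every irreducible component $J$ of
$E(X,Z,k)$ satisfies
$$\dim J\geq\dim Z+k-c(k,\delta).$$
\end{Prop}

\proofof{Proposition \ref{induct}}
We use induction on $k+\delta$. Notice that $c(-1,\delta)=c(k,0)=0$ and
that, for $k\geq0$ and $\delta\geq1$,
\begin{equation}
\label{pascal}
c(k,\delta)=c(k-1,\delta)+c(k,\delta-1)+1 .
\end{equation}

\begin{Step}
The proposition holds if $k=-1$ or $\delta=0$.
\end{Step}

In both cases the general fibre over $Z$ is empty. A component of
$f^{-1}(Z)$ then has dimension at least $\dim Z+k$ and maps into a
proper analytic subset of $Z$. Its fibres have dimension greater than
$k$ at every point. So $E(X,Z,k)=f^{-1}(Z)$, and the inequality
follows.

From now on $k\geq0$ and $\delta\geq1$. After removing from $X$ the
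other components of $E(X,Z,k)$, we may assume that $E(X,Z,k)=J$. All
fibres of $f|_J$ then have dimension greater than $k$. Thus the closure
$S$ of $f(J)$ satisfies
\begin{equation}
\label{image}
\dim S\leq\dim J-k-1 .
\end{equation}

\begin{Step}
There are a hyperplane $H$ and a component $J'$ of
$E(X\cap(Y\times H),Z,k-1)$ such that the closure $Z'$ of $f(J')$
contains $S$ and
\begin{equation}
\label{section}
\dim J'\geq\dim Z+k-1-c(k-1,\delta).
\end{equation}
\end{Step}

Consider the smooth points of $J$ at which $f|_J$ has maximal rank. The
hyperplanes which meet a fibre of $f|_J$ transversally at such a point
form a nonempty open set. Choose $H$ in this set so that $Y\times H$
contains none of the countably many components of $f^{-1}(Z)$. Then
$X\cap(Y\times H)$ satisfies $(*)$ for $k-1$. Its general fibre over
$Z$ has dimension at most $k-1$ and, by B\'ezout's theorem, degree at
most $\delta$.

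By transversality, some component of $J\cap(Y\times H)$ has dense image
in $S$. It lies in $E(X\cap(Y\times H),Z,k-1)$. Let $J'$ be a component
of the latter set which contains it. Inequality (\ref{section}) is the
induction hypothesis.

\begin{Step}
$\dim J\geq\dim J'-c(k,\delta-1)$.
\end{Step}

We may assume that $\dim J<\dim J'$. At a point of $J'\setminus J$
lying over $z$, the fibre $X_z$ has dimension $k$, and so has
$X_z\cap H$. This has two consequences. First,
$$\dim Z'\geq\dim J'-k .$$
Second, for general $z\in Z'$ some $k$-dimensional component of $X_z$
is contained in $H$.

By (\ref{image}), $S$ is a proper subset of $Z'$. So $\dim X_z\leq k$
for general $z\in Z'$. Put $X'=X\setminus(Y\times H)$. This set
satisfies $(*)$, and Lemma \ref{semi} shows that
$\deg_kX'_z\leq\delta-1$ for general $z\in Z'$. Since
$S\subset Z'\subset Z$, we have $E(X',Z',k)=J\setminus(Y\times H)$,
which is not empty. The induction hypothesis gives
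$$\dim J\geq\dim Z'+k-c(k,\delta-1)\geq\dim J'-c(k,\delta-1).$$

The proposition follows from Step 3, (\ref{section}) and
(\ref{pascal}).
\qed

\section{Maps with discrete general fibre.}

Without properness the images used above need not be analytic, so we
work in the source. The argument is that of Gaffney and Lazarsfeld
\cite{GL}, with infinite multiplicities allowed. It rests on
Grothendieck's connectedness theorem (\cite[XIII, 2.1]{SGA},
\cite[\S3.1]{FOV}): {\it if a germ $S$ is defined by $d$ equations in
an irreducible analytic germ of dimension $m$, and the components of
$S$ are divided into two nonempty groups, then the two unions meet in
dimension at least $m-d-1$.}

\proofof{Theorem \ref{discrete}}
Fix $x\in\Exc(f)$. We must show that $\dim_x\Exc(f)\geq d-\delta$.
Replace $X$ by a component of its germ at $x$ which contains a curve of
the fibre through $x$. Thus $X$ is irreducible at $x$.

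For $z\notin\Exc(f)$ let $e(z)$ be the degree of the finite germ of $f$
at $z$, and put $e=\infty$ on $\Exc(f)$. By hypothesis, all finite
values of $e$ are at most $\delta$. If distinct points $z',z''$ of one
fibre are close enough to $z$, then $e(z')+e(z'')\leq e(z)$.

We construct irreducible germs $Z_m$ at $x$, with $\dim Z_m\geq d-m+1$,
on which $e\geq m$. Then $Z_{\delta+1}\subset\Exc(f)$, which proves the
theorem. Take $Z_1=X$. If $Z_m\subset\Exc(f)$, take $Z_{m+1}=Z_m$.

Otherwise consider the germ $S$ of $Z_m\times_YX$ at $(x,x)$. It is
defined by $d$ equations in the irreducible germ $Z_m\times X$. The
diagonal $\Delta\cong Z_m$ is a component of $S$, because $f$ is finite
at the general point of $Z_m$. The union $S'$ of the other components
is not empty, because $S$ contains $\{x\}\times f^{-1}(f(x))$. Hence
$\dim(\Delta\cap S')\geq\dim Z_m-1$. A point $(z,z)$ of $\Delta\cap S'$
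is a limit of pairs $(z',z'')$ of distinct points of one fibre, with
$z'\in Z_m$. So $e(z)\geq m+1$, and we can take for $Z_{m+1}$ a
component of $\Delta\cap S'$ of maximal dimension.
\qed

\section{Domains of existence.}

When the monodromy is infinite there is no finite branched covering to
work with. We use instead the largest domain on which a multivalued
locally constant object is defined.

Let $B\subset\C^d$ be a ball, $D\subset B$ a hypersurface, and $\cS$ a
locally constant sheaf of sets on $B\setminus D$. Removing $D$ does not
disconnect a connected open set. Therefore two sections of $j_*\cS$
over such a set are equal as soon as they have one germ in common. In
particular, the \'etale space of $j_*\cS$ is Hausdorff.

\begin{Def}
A {\bf domain of existence} is a connected Hausdorff space $V$ with a
local homeomorphism $\pi:V\to B$, such that for some $\cS$ there is a
covering map over $B$ from a connected component of the \'etale space
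of $j_*\cS$ onto $V$.
\end{Def}

\begin{Prop}
\label{stein}
Every domain of existence is a Stein manifold.
\end{Prop}

This is a variant of the theorem of Grauert and Remmert on domains with
thin boundary \cite{GR}. For finite sheaves its algebraic counterpart
is the affineness of the maximal \'etale locus; see \cite{Ze}. We give
a direct proof, beginning with a Hartogs lemma.

\begin{Lem}
\label{hartogs}
Let $\Omega_0\subset\Omega$ be nonempty convex open subsets of $\C^m$.
Let $\Delta=\{|z|<\beta\}$ and $A=\{\alpha<|z|<\beta\}$, with
$0<\alpha<\beta$, and put $H=(\Omega_0\times\Delta)\cup(\Omega\times A)$.
Let $\varphi:\Omega\times\Delta\to B$ be a holomorphic submersion. Then
every lifting of $\varphi|_H$ to a domain of existence extends to a
lifting of $\varphi$.
\end{Lem}

\proofof{Lemma \ref{hartogs}}
As $H$ is simply connected, we may lift further to the \'etale space of
$j_*\cS$. Put $D'=\varphi^{-1}(D)$. A submersion is locally a
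projection, so pulling back by $\varphi$ commutes with $j_*$. We must
therefore extend a section $\sigma$ of the locally constant sheaf
$\varphi^{-1}\cS$ from $H\setminus D'$ to
$(\Omega\times\Delta)\setminus D'$.

Let $\Omega_1\supset\Omega_0$ be the union of all balls
$U\subset\Omega$ such that $\sigma$ extends from $(U\times A)\setminus D'$
to $(U\times\Delta)\setminus D'$. These extensions are unique, so they
glue. Let $\Sigma$ be the proper analytic set of those $w\in\Omega$ for
which $\{w\}\times\Delta\subset D'$. It suffices to show that
$\Omega\setminus\Sigma\subset\Omega_1$. As $\Omega\setminus\Sigma$ is
connected, we need only prove that a point $w_0\notin\Sigma$ in the
closure of $\Omega_1$ belongs to $\Omega_1$.

Choose $t\in(\alpha,\beta)$ and a ball $U$ around $w_0$ such that
$U\times\{|z|=t\}$ misses $D'$. Put
$P=(U\times\{|z|\leq t\})\setminus D'$. Over the complement $U'$ of a
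proper analytic subset of $U$, the space $P$ is a fibre bundle whose
fibres are punctured discs. It has the section $w\mapsto(w,t)$. So
$\pi_1(P|_{U'})$ is generated by loops in one fibre and loops in this
section. It maps onto $\pi_1(P)$, where the loops in the section become
trivial. Hence $\pi_1(P)$ is generated by loops in the fibre over a
point $w_1\in U'\cap\Omega_1$.

These loops fix the germ of $\sigma$ at $(w_1,t)$, which therefore
extends over $P$. The extension agrees with $\sigma$ on the connected
set $P\cap(U\times A)$. Thus $U\subset\Omega_1$.
\qed

\proofof{Proposition \ref{stein}}
For $p\in V$ and a unit vector $\xi\in\C^d$, let $R_\xi(p)$ be the
largest radius of a disc on which the map $t\mapsto\pi(p)+t\xi$ lifts
through $p$. The function $R_\xi$ is positive and lower semicontinuous,
and $R=\inf_\xi R_\xi$ is the continuous boundary distance of $V$. By
Oka's theorem \cite{Oka}, an unramified domain over $\C^d$ is Stein if
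$-\log R$ is plurisubharmonic. So it suffices to show that each
$-\log R_\xi$ is plurisubharmonic.

Let $\gamma$ be a holomorphic map from a neighbourhood of the closed
unit disc to $V$. Let $h$ be a polynomial such that
$R_\xi(\gamma(z))>|e^{h(z)}|$ for $|z|=1$. We have to show that
$R_\xi(\gamma(z))\geq|e^{h(z)}|$ for $|z|<1$. Consider the submersion
$$\varphi(t,\eta,z)=\pi(\gamma(z))+te^{h(z)}\xi+\eta,
\qquad t\in\C,\ \eta\in\C^d .$$
It has a lifting, extending $\gamma$, on the compact set
$$\{\eta=0,\ t=0,\ |z|\leq1\}\cup\{\eta=0,\ |t|\leq1,\ |z|=1\},$$
and hence on a neighbourhood of this set. For small $\varepsilon$, that
neighbourhood contains a set $H$ as in Lemma \ref{hartogs}, with
$\Omega=\{|t|<1,\ |\eta|<\varepsilon\}$, with $0\in\Omega_0$ and with
$\alpha<1<\beta$. By the maximum principle,
$\varphi(\Omega\times\Delta)\subset B$. So $\varphi$ lifts on
$\Omega\times\Delta$, and setting $\eta=0$ gives the required
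inequality.
\qed

\section{Purity of local monodromy.}

Write $\lambda(y)=\lambda(\Gamma_y)$. This function is constant on the
strata of a Whitney stratification of $(Y,D)$. It is upper
semicontinuous, because for $y'$ near $y$ the group $\Gamma_{y'}$ is
conjugate to a subgroup of $\Gamma_y$. So the sets $\{\lambda\geq s\}$
are closed unions of strata, and therefore analytic.

We attach to $\lambda$ a class of {\it admissible} subgroups of
$GL_r(\C)$. For $v$ these are the pointwise stabilizers of subspaces,
for $a$ the groups of units of unital subalgebras, and for $g$ the
connected algebraic subgroups. In each case $\lambda$ is strictly
increasing on admissible subgroups. Moreover, $\Gamma_y$ lies in a
smallest admissible subgroup $C_y$, and $\lambda(C_y)=\lambda(y)$. For
$g$ this holds because $\pi_1(B_y\setminus D)$ is generated by
meridians, and a group generated by unipotent matrices has connected
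Zariski closure.

\begin{Lem}
\label{codimone}
Let $Z$ be an irreducible analytic germ at $y\in Y$, and let $s$ be the
generic value of $\lambda$ on $Z$. If $\lambda(y)>s$, then the germ
$Z'=Z\cap\{\lambda>s\}$ has codimension one in $Z$.
\end{Lem}

\proofof{Lemma \ref{codimone}}
Suppose that its codimension is at least two. Take representatives in a
small ball $B$. Let $\hat Z$ be the normalization of $Z$ and let
$\hat Z'$ be the inverse image of $Z'$. On $Z\setminus Z'$ we have
$\lambda=s$. By semicontinuity and strict monotonicity, the conjugacy
class of $C_z$ is locally constant there. As $\hat Z\setminus\hat Z'$
is connected, it is the class of a single group $C$.

Let $\cS$ be the locally constant sheaf on $B\setminus D$ with stalks
${\rm Isom}(\C^r,\cL_b)/C$. A germ of $j_*\cS$ at $z$ is a class $uC$
such that $\Gamma_z\subset uCu^{-1}$. Let $N$ be the normalizer of $C$.
The discrete group $N/C$ acts freely on $j_*\cS$ from the right. Let
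$V$ be the quotient of the \'etale space by this action. If two
sections over a connected open set differ by an element of $N/C$ at one
point, they do so everywhere. Hence $V$ is Hausdorff and the quotient
map is a covering. By Proposition \ref{stein}, the components of $V$
are Stein.

The points of $V$ over $z$ correspond to the conjugates of $C$ which
contain $\Gamma_z$. There is exactly one if $z\in Z\setminus Z'$,
namely $C_z$. There is none if $z=y$, since $\lambda(C_y)>s$. So the
map $\hat Z\setminus\hat Z'\to B$ has a unique lifting to $V$. It is
holomorphic, since by uniqueness it is given locally by sections of
$V$. Its image lies in one component of $V$, which we embed as a closed
submanifold of some $\C^m$. As $\hat Z$ is normal and $\hat Z'$ has
codimension at least two, the lifting extends to $\hat Z$. This gives a
point of $V$ over $y$, a contradiction.
\qed

\proofof{Theorem \ref{mono}}
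Let $\lambda(y)\geq s$. For $t=0,\dots,s$ we find an irreducible germ
$Z_t$ at $y$, of codimension at most $t$, on which $\lambda\geq t$.
Take $Z_0=Y$. If the generic value of $\lambda$ on $Z_t$ exceeds $t$,
take $Z_{t+1}=Z_t$. Otherwise Lemma \ref{codimone} provides $Z_{t+1}$.
The germ $Z_s$ proves part 1.

For part 2 we may assume that $D\neq\emptyset$. Pull $\cL$ back to the
complement of the cone over $D$ in $\C^{n+1}$. The local monodromy
group at the origin is $\Gamma$. At any other point it is the local
group of the corresponding point of $\PP^n$. For
$s=\min\{n,\lambda(\Gamma)\}$ the set $\{\lambda\geq s\}$ contains the
origin, and by part 1 it has positive dimension there. So it contains a
nonzero point.
\qed

\proofof{Corollary \ref{point}}
Part 1 follows by taking $\lambda=a$, since an irreducible group spans
the whole matrix algebra. Taking $\lambda=v$, we see that a local
system of rank at most $n$ has a point at which all local invariants
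are global. Applied to ${\cal H}om(\cL,\cL')$, this gives a nonzero
homomorphism $\cL\to\cL'$ and proves part 2. Applied to $R^qf_*\C$, it
proves part 3, because globally invariant classes extend to $X$ by
Deligne's theorem \cite[4.1.1]{De}.
\qed

\section{The vanishing theorem.}

We shall resolve $j_*\cL$ by sheaves coming from domains of existence.
On each stalk, the resolution is the standard complex of chains in the
ordered set of nonzero subspaces.

\proofof{Theorem \ref{vanish}}
Put $\cF=j_*\cL$, and first let $Y=B$ be a ball. For $0\leq m\leq r-1$,
let $V_m$ be the set of all chains of subspaces
$$0\neq W_0\subsetneq W_1\subsetneq\dots\subsetneq W_m\subset\cF_y,
\qquad y\in B .$$
Sections of $\cF$ over a connected open set which are linearly
independent in one stalk are independent in every stalk. So a chain at
$y$ determines a chain at each nearby point. This makes $V_m$ a
Hausdorff space with a local homeomorphism $\pi_m:V_m\to B$. The spaces
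$W_0$ form a local system $\cW_m$ on $V_m$.

Fix the dimensions of the $W_i$, and let $s=\dim W_m$. The independent
$s$-tuples of germs form a union of components of the \'etale space of
$j_*(\cL^{\oplus s})$. Sending a tuple to the chain spanned by its
initial segments of the given lengths is a covering map. So every
component of $V_m$ is a domain of existence, and it is Stein by
Proposition \ref{stein}. By \cite{AF}, it has the homotopy type of a CW
complex of dimension at most $d$. Put $\cK_m=\pi_{m!}\cW_m$. The
functor $\pi_{m!}$ is exact, and Poincar\'e duality gives
\begin{equation}
\label{af}
H^i_c(B,\cK_m)=H^i_c(V_m,\cW_m)=H_{2d-i}(V_m,\cW_m)=0
\qquad\mbox{for }i<d.
\end{equation}

The stalk of $\cK_m$ at $y$ is the direct sum of the spaces $W_0$, over
all chains at $y$. Write $(w;W_0,\dots,W_m)$ for the vector $w\in W_0$
in such a summand. The formulas
$$\partial(w;W_0,\dots,W_m)=\sum_{i=0}^m(-1)^i
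(w;W_0,\dots,\widehat{W_i},\dots,W_m),\qquad\partial(w;W_0)=w,$$
are compatible with passing to nearby points. They define a complex of
sheaves
\begin{equation}
\label{res}
0\to\cK_{r-1}\to\dots\to\cK_1\to\cK_0\to\cF\to0 .
\end{equation}
This complex is exact. Indeed, if $\cF_y=0$, then all its stalks at $y$
vanish. Otherwise a contracting homotopy at $y$ is given by
$w\mapsto(w;\cF_y)$ and
$$(w;W_0,\dots,W_m)\mapsto(-1)^{m+1}(w;W_0,\dots,W_m,\cF_y),$$
where the right side is read as zero if $W_m=\cF_y$.

By (\ref{res}), the group $H^i_c(B,\cF)$ vanishes as soon as
$H^{i+m}_c(B,\cK_m)=0$ for all $m\leq r-1$. By (\ref{af}), this is so
when $i\leq d-r$. Part 1 is proved.

Now let $Y=\PP^n$. We may enlarge $D$ so that it is not empty, without
changing $\cF$. Pull $\cL$ back to the complement of the cone over $D$,
and let $\hat\cF$ be its direct image on $\C^{n+1}$. Outside the
origin, $\hat\cF$ is the inverse image of $\cF$. Let $B$ be the unit
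ball and $S$ its boundary. As $\hat\cF$ is constant along open rays,
$H^i(\bar B,\hat\cF)=0$ for $i>0$. So part 1 gives
$$H^i(S,\hat\cF)=H^{i+1}_c(B,\hat\cF)=0\qquad\mbox{for }1\leq i\leq n-r.$$
The Gysin sequence of the circle bundle $S\to\PP^n$ now shows that
multiplication by the hyperplane class is an isomorphism
$H^{i-2}(\PP^n,\cF)\to H^i(\PP^n,\cF)$ for $1\leq i\leq n-r$. This is
part 2.
\qed

For the last proof we need the local invariant cycle theorem
(\cite[6.2.9]{BBD}; for the analytic case see \cite{Sa}): {\it for a
projective surjective map of connected manifolds, the image of
$H^p(f^{-1}(y),\Q)$ in $H^p(F,\Q)$ is the space of invariants of the
local monodromy group at $y$.}

\proofof{Theorem \ref{betti}}
Replace $Y$ by a small ball around $y_0$, and let $D$ be a hypersurface
containing the critical values of $f$. Put $R^p=R^pf_*\Q$ and
$W=f^{-1}(y_0)$. For $p<q$ the specialization maps are injective at all
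points, so $R^p=j_*j^*R^p$ by the theorem just quoted. For $p>0$ this
sheaf has generic rank $\tilde b_p(F)$. The sheaf $R^0$ is the sum of
$\Q$ and the direct image of a local system of rank $\tilde b_0(F)$.

Suppose that the conclusion fails. Then $q-p+1\leq d-\tilde b_p(F)$ for
all $p<q$. For a constructible sheaf, cohomology with support in $y_0$
equals cohomology with compact supports in a small ball. So Theorem
\ref{vanish}, together with the vanishing of $H^i_{y_0}(\Q)$ for
$i<2d$, gives
$$H^{q-p+1}_{y_0}(R^p)=0\qquad\mbox{for all }p<q .$$
Hence, in the spectral sequence
$$E_2^{i,p}=H^i_{y_0}(R^p)\ \Longrightarrow\ H^{i+p}_W(X,\Q),$$
all differentials leaving $E^{0,q}$ vanish.

A nonzero class in the kernel of specialization at $y_0$ defines a
section of $R^q$ which vanishes outside $D$. By injectivity at the
other points, it vanishes outside $y_0$. Thus $E_2^{0,q}\neq0$, and so
$H^q_W(X,\Q)\neq0$. By duality this group is $H_{2\dim X-q}(W,\Q)$,
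which is zero because $2\dim X-q>2\dim W$. This contradiction ends the
proof.
\qed

\begin{thebibliography}{99}

\bibitem{AF} A. Andreotti, T. Frankel, {\it The Lefschetz theorem on
hyperplane sections}, Ann. of Math. 69 (1959), 713--717.

\bibitem{BBD} A. Beilinson, J. Bernstein, P. Deligne, {\it Faisceaux
pervers}, Ast\'erisque 100 (1982).

\bibitem{De} P. Deligne, {\it Th\'eorie de Hodge II}, Publ. Math.
IH\'ES 40 (1971), 5--57.

\bibitem{EHU} D. Eisenbud, C. Huneke, B. Ulrich, {\it Heights of ideals
of minors}, Amer. J. Math. 126 (2004), 417--438.

\bibitem{EG} E. G. Evans, P. Griffith, {\it The syzygy problem}, Ann.
of Math. 114 (1981), 323--333.

\bibitem{FOV} H. Flenner, L. O'Carroll, W. Vogel, {\it Joins and
Intersections}, Springer, 1999.

\bibitem{GL} T. Gaffney, R. Lazarsfeld, {\it On the ramification of
branched coverings of $\PP^n$}, Invent. Math. 59 (1980), 53--58.

\bibitem{GR} H. Grauert, R. Remmert, {\it Konvexit\"at in der komplexen
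Analysis}, Comment. Math. Helv. 31 (1956), 152--183.

\bibitem{GG} M. Green, P. Griffiths, {\it Algebraic cycles and
singularities of normal functions}, in: Algebraic Cycles and Motives,
vol. 1, Cambridge Univ. Press, 2007.

\bibitem{EGA} A. Grothendieck, {\it \'El\'ements de g\'eom\'etrie
alg\'ebrique IV}, Publ. Math. IH\'ES 32 (1967).

\bibitem{SGA} A. Grothendieck, {\it Cohomologie locale des faisceaux
coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)},
North-Holland, 1968.

\bibitem{KM} M. Kim, L. Manivel, {\it On branched coverings of some
homogeneous spaces}, Topology 38 (1999), 1141--1160.

\bibitem{KT} M. Kwieci\'nski, P. Tworzewski, {\it Finite sets in fibres
of holomorphic maps}, arXiv:alg-geom/9606008.

\bibitem{La} R. Lazarsfeld, {\it A Barth-type theorem for branched
coverings of projective space}, Math. Ann. 249 (1980), 153--162.

\bibitem{Oka} K. Oka, {\it Sur les fonctions analytiques de plusieurs
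variables IX}, Japan. J. Math. 23 (1953), 97--155.

\bibitem{Sa} M. Saito, {\it Modules de Hodge polarisables}, Publ. RIMS
24 (1988), 849--995.

\bibitem{Ta} H. Tango, {\it On $(n-1)$-dimensional projective spaces
contained in the Grassmann variety ${\rm Gr}(n,1)$}, J. Math. Kyoto
Univ. 14 (1974), 415--460.

\bibitem{Tu} Y.-C. Tu, {\it Higher ramification loci over homogeneous
spaces}, arXiv:1310.5657.

\bibitem{Tw} P. Tworzewski, {\it Intersection theory in complex
analytic geometry}, Ann. Polon. Math. 62 (1995), 177--191.

\bibitem{Ze} I. Zelich, {\it The Miracle of Flatness in Algebraic
Geometry}, arXiv:2607.17406.

\end{thebibliography}

\end{document}
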